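# Equilibrium Uniqueness in the Melitz Model with Many Asymmetric Countries

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove uniqueness of equilibrium in the Melitz model with any number of asymmetric countries and no parametric restriction on firm heterogeneity. Real wages are unique, as are relative wages among countries connected by trade. The argument extends to additive preferences with variable markups, several industries, and corner solutions for entry. If fixed export costs are paid in the exporter's labor, no restriction on the elasticity of substitution $\sigma>1$ is needed. If they are paid in destination labor, uniqueness holds under CES demand for $\sigma\ge 3/2$. This threshold is sharp: for every $\sigma\in(1,3/2)$ we construct a four-country economy with at least three equilibria. We also prove existence and extend uniqueness to several factors, multinational production, and intermediate inputs.

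## 1 Introduction

The model of Melitz (2003) is the standard description of trade among firms that differ in productivity. A firm in country $i$ pays an entry cost, draws productivity $\vartheta$ from a distribution $G_i$, and serves each market $n$ in which it can cover a fixed cost. Under constant-elasticity (CES) demand with elasticity $\sigma>1$, free entry requires

$$
\sum_{n=1}^N\int\Big[\frac{(\sigma-1)^{\sigma-1}}{\sigma^\sigma}\,B_n^\sigma\Big(\frac{w_i\tau_{in}}{\vartheta}\Big)^{1-\sigma}-w_if_{in}\Big]_+dG_i(\vartheta)=w_iF_i .
$$

In this condition $w_i$ is the wage, $B_n$ is an endogenous demand shifter, $\tau_{in}$ is an iceberg trade cost, and $f_{in}$ and $F_i$ are the labor requirements of market access and entry. Market clearing closes the system. Counterfactual calculations presume that this system has only one solution.

Melitz establishes uniqueness for symmetric countries facing symmetric conditions. With asymmetric countries, Pareto productivity with a common shape parameter reduces the model to a constant-elasticity gravity system. Uniqueness theorems for such systems are given by Alvarez and Lucas (2007), Allen, Arkolakis and Li (2015), Allen, Arkolakis and Takahashi (2020), and Bifulco et al. (2022). For gravity models with several industries and scale economies, Kucheryavyy, Lyn and Rodríguez-Clare (2023) prove uniqueness for two countries, frictionless trade, or a small open economy.

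Quantitative work has moved beyond the Pareto case, to lognormal productivity (Head, Mayer and Thoenig, 2014), truncated distributions (Melitz and Redding, 2015), and nonparametric specifications (Adão, Arkolakis and Ganapati, 2020). Trade elasticities then vary across country pairs and with prices, so the gravity theorems do not apply. The closest results concern very few countries. Demidova and Rodríguez-Clare (2013) treat two countries and a small open economy, and Nakamoto (2020) gives a graphical argument for two countries with an outside good. To our knowledge, the many-country problem has remained open.

We resolve it. Theorem 3.1 proves uniqueness of equilibrium prices for arbitrary distributions of variable and fixed costs. It covers CES demand and the additive preferences with variable markups of Krugman (1979) and Dhingra and Morrow (2019). Theorem 3.2 proves existence, and Corollary 3.1 shows that the entire equilibrium is unique in the usual one-industry specifications.

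The answer depends on who receives the fixed cost of exporting. Many applications, including Eaton, Kortum and Kramarz (2011), pay it to workers in the destination. An exporter then uses two countries' labor in combination. Under CES demand, uniqueness survives for all economies if and only if $\sigma\ge3/2$ (Theorems 3.1 and 4.1).

Our argument has several antecedents. We treat revenue deflated by the demand shifter as the output of a competitive firm, following Spence (1976) and Dhingra and Morrow (2019). This does not itself give uniqueness, because competitive production economies can have several equilibria even with Cobb–Douglas consumers (Kehoe, 1985). Mas-Colell (1991) obtains uniqueness under strong substitutability in preferences and technology, and Scarf and Wilson (2005) obtain it in the Ricardian model; see Toda and Walsh (2024) for a survey. Comparing equilibria through logarithms of prices is familiar from the convex programs of Nenakov and Primak (1983) and Jain and Varadarajan (2006). Our main step is a global inequality that accommodates joint supply to many markets and complementary inputs from different countries. It weights each market by the geometric mean of its expenditures in the two equilibria being compared.

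Section 2 sets out the model, and Section 3 gives the uniqueness and existence theorems. Section 4 constructs multiple equilibria, Section 5 gives extensions, and Section 6 closes. Proofs are in the appendices.

## 2 The Model

Country $i\in\{1,\dots,N\}$ has labor $L_i>0$ and wage $w_i$. There are finitely many markets $m$. Market $m$ lies in country $n(m)$ and receives expenditure $E_m=\alpha_m w_{n(m)}L_{n(m)}$. The shares $\alpha_m>0$ sum to one within each country.

A firm that sells quantity $q$ in market $m$ earns revenue $B_mR_m(q)$ and takes $B_m>0$ as given. We call $R_m(q)$ real revenue. Two specifications lead to this form.

In the first, each country is one market, and each of its $L_n$ consumers has additive utility $\int u_n(q_\nu)\,d\nu$ over varieties $\nu$. Then $R_m(q)=q\,u_n'(q/L_n)$, and $1/B_m$ is the marginal utility of income.

In the second, utility is Cobb–Douglas over CES industries. We call market $m$ *CES* if $R_m(q)=q^{1-1/\sigma_m}$ with $\sigma_m>1$. Its price index $P_m$ satisfies

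$$
E_m/B_m=(E_m/P_m)^{1-1/\sigma_m}. \tag{1}
$$

Hence $w_{n(m)}/B_m$ determines the real wage $w_{n(m)}/P_m$. In a CES market, a firm's profit before fixed costs is the fraction $1/\sigma_m$ of its revenue and is proportional to $B_m^{\sigma_m}w_i^{1-\sigma_m}$.

There are finitely many types of entrant. Type $k$ is based in a country $i$ and pays $F_k>0$ units of its labor to obtain a draw $\omega$ from an arbitrary probability distribution. For each market, the draw specifies:

- a unit labor requirement $c_m(\omega)\in(0,\infty]$, including trade costs;
- a fixed cost $f_m(\omega)\in[0,\infty)$ in origin labor;
- a fixed cost $g_m(\omega)\in[0,\infty)$ in destination labor.

The value $c_m=\infty$ means that the market is inaccessible. Destination-paid costs occur only in a set $\mathcal D$ of CES markets, which may be empty. Expected profit is

$$
\Pi_k(w,B)=\mathbb E_k\sum_m\Big[\max_{q\ge0}\{B_mR_m(q)-w_ic_mq\}-w_if_m-w_{n(m)}g_m\Big]_+-w_iF_k. \tag{2}
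$$

We maintain the following assumption throughout.

**Assumption 2.1 (Profit functions).** *Each $R_m$ is continuous, vanishes at zero, and is positive somewhere. For each $c>0$, the function $R_m(q)-cq$ has a unique maximizer. Each $\Pi_k$ is finite at all positive prices.*

An *equilibrium* consists of positive prices $(w,B)$, entrant masses $M_k\ge0$, and optimal decisions by firms, such that:

1. $\Pi_k(w,B)\le0$ for every $k$, with equality if $M_k>0$;
2. total revenue in each market $m$ equals $E_m$;
3. labor demand in each country $i$ equals $L_i$.

Firms that are indifferent about serving a market may randomize.

A *sale* is a firm–market pair with positive quantity. Let $\mu$ be the finite measure that records the equilibrium mass of sales. Each sale has an origin $i$, a market $m$, a destination $n=n(m)$, revenue $r$, and a destination payment $d=w_ng_m<r$.

By free entry, the labor income of country $i$ is the integral of $r-d$ over sales from $i$ plus the integral of $d$ over sales to $i$. Its expenditure is the integral of $r$ over sales to $i$. Equating the two gives

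$$
\int_{\text{sales from }i}(r-d)\,d\mu=\int_{\text{sales to }i}(r-d)\,d\mu,\qquad i=1,\dots,N. \tag{3}
$$

The *trade network* links two countries if a positive mass of sales runs from one to the other.

## 3 Uniqueness and Existence

### 3.1 Uniqueness

We compare an equilibrium with a second positive price vector $(w',B')$. Define

$$
x_i=\ln(w_i'/w_i),\qquad \beta_m=\ln(B_m'/B_m),\qquad \zeta_m=x_{n(m)}-\beta_m .
$$

In a CES market, $\zeta_m$ is a positive multiple of the log change in the real wage. For a sale in market $m$, put $\sigma=\sigma_m$ if $m\in\mathcal D$ and $\sigma=1$ otherwise, and let

$$
X=r/\sigma,\qquad \varphi=d/X,\qquad s=e^{(x_n-x_i)/2},\qquad t=\sigma(\beta_m-x_i).
$$

A sale must cover its fixed costs, so $0\le\varphi\le1$. Finally, set $h(s)=s\ln s-s+1$, which is positive except at $s=1$, and

$$
K_\sigma(s,t,\varphi)=2\sigma h(s)+(e^t-\varphi s^2)_+-st+\varphi(2s-1)-1. \tag{4}
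$$

**Lemma 3.1 (Price comparison).** *Let $(w,B)$ be equilibrium prices with sales measure $\mu$. If $\Pi_k(w',B')\le0$ for every $k$, then*

$$
\sum_mE_m\,e^{x_{n(m)}/2}\,\zeta_m\ \ge\ \int e^{x_i/2}\,X\,K_\sigma(s,t,\varphi)\,d\mu. \tag{5}
$$

**Lemma 3.2 (Sign of the remainder).** *Let $s>0$, $t\in\mathbb R$, and $\varphi\in[0,1]$. Suppose that either $\sigma\ge3/2$, or $\sigma\ge1$ and $\varphi=0$. Then $K_\sigma(s,t,\varphi)\ge0$, with equality only if $s=1$ and $t=0$.*

Lemma 3.2 applies to every sale under the next assumption, which is vacuous when all fixed costs are paid at the origin.

**Assumption 3.1 (Destination-paid costs).** *For every $m\in\mathcal D$, $\sigma_m\ge3/2$.*

**Theorem 3.1 (Uniqueness).** *Suppose Assumption 3.1 holds, and let $(w,B)$ and $(w',B')$ be equilibrium prices. Then:*

*(i) $w'_{n(m)}/B'_m=w_{n(m)}/B_m$ in every market;*

*(ii) $w_i'/w_i$ is constant on each connected component of the trade network of either equilibrium.*

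*In particular, if some equilibrium has a connected trade network, equilibrium prices are unique up to the choice of numeraire.*

The weight on $\zeta_m$ in (5) equals $\sqrt{E_mE_m'}$. Exchanging the two equilibria therefore reverses the sign of the left side, while the right side remains nonnegative. Both must vanish. Appendices A.1–A.3 give the proofs, which need neither differentiable aggregate demand nor interior entry.

When all markets are CES, part (i) and Equation (1) show that every country's welfare is unique. Entrant masses need not be unique in general, since two types could be identical. Corollary 3.1 below determines them in the one-industry model.

### 3.2 Existence

Say that a type *reaches* market $m$ if $c_m<\infty$ with positive probability.

**Assumption 3.2 (Market access).** *Every market is reached by some type. For each nonempty proper subset of countries, some type based in that subset reaches a market outside it.*

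**Theorem 3.2 (Existence).** *Under Assumption 3.2, an equilibrium exists.*

The proof, in Appendix A.4, projects net demand onto the set of prices at which entry is unprofitable, as in Kehoe (1980).

**Corollary 3.1 (The one-industry model).** *Suppose Assumptions 3.1 and 3.2 hold and each country has one market and one type. Suppose also that, at all positive prices, indifference between making and not making a sale has probability zero. If some equilibrium has a connected trade network, then it is the only equilibrium, up to the numeraire and null sets of firms.*

*In particular, let trade costs and fixed costs be finite constants for each country pair, and let each productivity distribution $G_i$ be atomless with support unbounded above. Exactly one equilibrium exists in each of the following cases:*

*(a) CES demand with $\sigma>1$ and fixed costs paid at the origin;*

*(b) CES demand with $\sigma\ge3/2$ and fixed costs divided in any way between origin and destination;*

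*(c) additive preferences and no fixed costs other than entry.*

In cases (a) and (b), Assumption 2.1 requires only a finite productivity moment of order $\sigma-1$. The corollary thus covers lognormal distributions and Pareto distributions with country-specific shapes. Appendix A.5 proves it.

## 4 Multiple Equilibria

### 4.1 Low Elasticities

**Theorem 4.1 (Sharpness).** *For every $\sigma\in(1,3/2)$, there is a four-country economy with destination-paid fixed costs that has at least three equilibria with distinct relative wages. Each country has one CES market with elasticity $\sigma$ and one type of entrant. All three trade networks are connected, and real wages are not the same in all three equilibria.*

The construction has two large and two small countries. Firms within a country are identical, and those in a small country are indifferent about one export market. Zero-profit conditions confine prices to a curve, along which market clearing reduces to one equation. The slope of that equation is governed by the second-order part of $K_\sigma$, which can be negative when $\sigma<3/2$. Appendix B gives the proof.

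### 4.2 Demand Outside the Model

Theorem 3.1 also relies on competition acting through a multiplicative demand shifter. Consider instead homothetic demand with a single aggregator (Matsuyama and Ushchev, 2017). A variety priced at $p$ in country $n$ receives expenditure share $S(p/A_n)$, where $A_n$ makes the shares sum to one. Take the kinked function

$$
S(z)=\min\{z^{-1/4},\,z^{-1},\,8z^{-4}\}.
$$

Let there be two countries with one unit of labor each. Unit labor requirements are $1/3$ at home and $4/3$ abroad, entry costs $5/6$, and there are no other fixed costs.

Set both wages to one and let $A_1,A_2$ be close to one. Log profit is concave in log price where profit is positive. The price $A_n$ is therefore optimal if cost divided by that price lies in $[1/5,1/2]$. The price $2A_n$ is optimal if the corresponding ratio lies in $[1/2,4/5]$. Domestic firms thus charge $A_n$ and earn revenue $1$, while exporters charge $2A_n$ and earn revenue $1/2$.

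With a mass $2/3$ of firms in each country, shares sum to one. Profit net of entry in either country is $(2-A_1^{-1}-A_2^{-1})/3$. When it is zero, labor demand equals total revenue, which is one. Hence every nearby pair with $A_1^{-1}+A_2^{-1}=2$ is an equilibrium, and consumption in country $n$ is proportional to $1/A_n$. The example is nongeneric, but it rules out an extension of Theorem 3.1 to all demand systems with variable markups.

## 5 Extensions

We consider three separate modifications of the model. Appendix C contains the proofs.

**Several factors.** Let country $i$ own a vector $\bar\ell_i$ of factors with prices $w_i\ge0$. Its income is $Y_i=w_i\cdot\bar\ell_i>0$, and $E_m=\alpha_mY_{n(m)}$. A type based in $i$ maximizes $B\cdot y-w_i\cdot\ell$ over an arbitrary set of plans $(y,\ell)$. Here $y\ge0$ lists expected real revenue by market, and $\ell$ lists expected use of home factors, including entry. Equilibrium is defined as before, and factors in excess supply have zero price.

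**Theorem 5.1 (Several factors).** *The ratios $Y_{n(m)}/B_m$ are the same in all equilibria. So are relative incomes within each connected component of the trade network of any equilibrium.*

This covers the model of Bernard, Redding and Schott (2007) with any numbers of countries, industries, and factors. It also allows overhead costs and technology adoption.

**Multinational production.** Let all markets be CES. As in Helpman, Melitz and Yeaple (2004), firms may produce abroad. After its draw, a firm chooses any set of plant locations. It supplies each market that it serves from one plant, using local labor at a constant unit requirement. All fixed costs, which may depend arbitrarily on the chosen plants and markets, are paid in home labor.

**Theorem 5.2 (Multinational production).** *The conclusions of Theorem 3.1 hold for all $\sigma_m>1$.*

**Intermediate inputs.** Let each country have one CES market. Replace labor in every cost by a Cobb–Douglas bundle of labor and the local CES composite. The bundle has price $w_i=W_i^{\gamma_i}P_i^{1-\gamma_i}$, where $W_i$ is the wage and $0<\gamma_i\le1$.

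**Theorem 5.3 (Intermediate inputs).** *If Assumption 3.1 holds and $\gamma_i\sigma_i>1$ for every $i$, the conclusions of Theorem 3.1 hold for bundle prices. In particular, real wages $W_i/P_i$ are unique.*

## 6 Conclusion

Uniqueness in the Melitz model requires neither symmetric countries nor Pareto productivity. When fixed costs are paid at home, it does not require constant markups either. Paying fixed costs in destination labor preserves uniqueness across all CES economies exactly when $\sigma\ge3/2$.

Our results do not cover revenue-raising tariffs, labor mobility, or general input–output links between industries. They also leave open the nonadditive quadratic preferences of Melitz and Ottaviano (2008) when there is no outside good.

## Appendix A Proofs for Section 3

### A.1 Proof of Lemma 3.1

*Step 1: Free entry.* For each sale, define $D=(e^t-\varphi s^2)_+-1+\varphi$. Consider the firm's maximal profit from that market at $(w',B')$, divided by $e^{x_i}$. We claim that it exceeds the equilibrium profit from the sale by at least $XD$.

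If $m\notin\mathcal D$, the firm can keep its quantity. Revenue is multiplied by $e^{\beta_m}$ and all costs by $e^{x_i}$. The difference is then $r(e^t-1)=XD$.

If $m\in\mathcal D$, equilibrium profit is $X-\varphi X-w_if_m$. At the new prices, profit before fixed costs is $Xe^{\sigma\beta_m-(\sigma-1)x_i}=Xe^{x_i}e^t$. Maximal profit divided by $e^{x_i}$ is therefore

$$
\big[Xe^t-\varphi Xs^2-w_if_m\big]_+\ \ge\ X(e^t-\varphi s^2)_+-w_if_m .
$$

This proves the claim.

A firm–market pair without a sale earns zero in equilibrium and at least zero at the new prices. For each type with $M_k>0$, it follows that

$$
0\ \ge\ M_k\big[e^{-x_i}\Pi_k(w',B')-\Pi_k(w,B)\big]\ \ge\ \int_{\text{type }k}XD\,d\mu .
$$

These integrals are finite because $X\le r$ and $D$ is bounded. Multiplying by $e^{x_i/2}$ and summing over types gives

$$
\int e^{x_i/2}XD\,d\mu\le0. \tag{A.1}
$$

*Step 2: Balanced payments.* Multiply (3) by $e^{x_i/2}$ and sum over countries. This gives $\int(r-d)(e^{x_n/2}-e^{x_i/2})\,d\mu=0$, or

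$$
\int e^{x_i/2}X(\sigma-\varphi)(s-1)\,d\mu=0. \tag{A.2}
$$

*Step 3: Combination.* Revenue in market $m$ totals $E_m$, and $\sigma\zeta_m=2\sigma\ln s-t$ for every sale there. Hence

$$
\sum_mE_me^{x_{n(m)}/2}\zeta_m=\int e^{x_i/2}X\,(2\sigma s\ln s-st)\,d\mu .
$$

By (4),

$$
K_\sigma=(2\sigma s\ln s-st)-2(\sigma-\varphi)(s-1)+D .
$$

Using (A.2), we obtain

$$
\sum_mE_me^{x_{n(m)}/2}\zeta_m=\int e^{x_i/2}X\,(K_\sigma-D)\,d\mu. \tag{A.3}
$$

Together with (A.1), this proves (5). ∎

### A.2 Proof of Lemma 3.2

If $s=1$, then $K_\sigma\ge e^t-t-1$, which is positive unless $t=0$. It remains to prove strict positivity for $s\ne1$.

Let $\rho\in(0,1]$. We have $u_+\ge\rho u$ for every real $u$, and minimization over $t$ gives $\rho e^t-st\ge s-s\ln(s/\rho)$. Consequently,

$$
K_\sigma\ \ge\ (2\sigma-1)h(s)+s\ln\rho+\varphi(2s-1-\rho s^2). \tag{A.4}
$$

*Case 1: $\varphi=0$ and $\sigma\ge1$.* Taking $\rho=1$ gives $K_\sigma\ge h(s)>0$.

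*Case 2: $\sigma\ge3/2$ and $s<1$.* Taking $\rho=1$ gives $K_\sigma\ge2h(s)-(s-1)^2$. This function and its first derivative vanish at $s=1$. Its second derivative, $2/s-2$, is positive on $(0,1)$, so the function is positive there.

*Case 3: $\sigma\ge3/2$ and $s>1$.* Take $\rho=(2s-1)/s^2\in(0,1)$. The last term in (A.4) vanishes, leaving

$$
K_\sigma\ \ge\ s\Big[\ln(2s-1)-2+\frac2s\Big].
$$

The bracket vanishes at $s=1$ and has derivative $2(s-1)^2/[s^2(2s-1)]$, which is positive for $s>1$. ∎

### A.3 Proof of Theorem 3.1

Both price vectors satisfy $\Pi_k\le0$, so Lemma 3.1 applies in both directions. Since $E'_m=E_me^{x_{n(m)}}$, the two left sides are

$$
\sum_m\sqrt{E_mE_m'}\,\zeta_m\qquad\text{and}\qquad-\sum_m\sqrt{E_mE_m'}\,\zeta_m .
$$

Both right sides are nonnegative by Lemma 3.2 and Assumption 3.1. Adding the inequalities shows that both are zero. Lemma 3.2 then gives $s=1$ and $t=0$ for almost every sale in either equilibrium.

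The equality $s=1$ means $x_i=x_n$, which proves (ii). Every market has a positive mass of sales because $E_m>0$. Hence $\sigma\zeta_m=2\sigma\ln s-t=0$ in every market, which proves (i). ∎

### A.4 Proof of Theorem 3.2

Write $p=(w,B)$. Let $z(p)$ have coordinates $-L_i$ for labor and $E_m/B_m$ for real revenue, so that $p\cdot z(p)=0$. Each $\Pi_k$ is convex, homogeneous of degree one, and continuous on the positive orthant. By dominated convergence, $\Pi_k(w,B)\to-w_iF_k$ as $B\to0$ with $w$ fixed. We can therefore choose a positive $p^\circ$, with coordinates summing to one, at which every $\Pi_k$ is negative.

*Step 1: A truncated problem.* For small $\epsilon>0$, let $C_\epsilon$ consist of the prices whose coordinates sum to one, are at least $\epsilon$, and satisfy $\Pi_k\le0$ for all $k$. This set is compact and convex and contains $p^\circ$. Brouwer's theorem gives a fixed point $p_\epsilon$ of $p\mapsto\operatorname{proj}_{C_\epsilon}(p+z(p))$. Thus

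$$
z(p_\epsilon)\cdot p\ \le\ z(p_\epsilon)\cdot p_\epsilon=0\qquad\text{for all }p\in C_\epsilon. \tag{A.5}
$$

Taking $p=p^\circ$ shows that every ratio $w_{n(m)}/B_m$ at $p_\epsilon$ is bounded uniformly in $\epsilon$.

*Step 2: The limit is positive.* Let $p_\epsilon\to(\bar w,\bar B)$ along a subsequence as $\epsilon\to0$. Step 1 gives $\bar B_m>0$ whenever $\bar w_{n(m)}>0$.

Suppose that $I=\{i:\bar w_i=0\}$ is nonempty. Then some type $k$ based in $I$ reaches a market $m$ with $\bar B_m>0$. If $I$ is a proper subset, this follows from the second part of Assumption 3.2. If $I$ contains every country, some $\bar B_m$ is positive and we use the first part.

For a draw with $c_m<\infty$, profit from a fixed quantity $q$ in market $m$ tends to $\bar B_mR_m(q)-\bar w_{n(m)}g_m$. This is positive for some $q$, because either $g_m=0$ or $R_m$ is unbounded. The entry cost tends to zero, so Fatou's lemma gives $\liminf\Pi_k(p_\epsilon)>0$, a contradiction. Hence the limit is strictly positive. Fix $\epsilon$ so small that all coordinates of $p=p_\epsilon$ exceed $\epsilon$.

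*Step 3: Market clearing.* The point $p^\circ$ satisfies Slater's condition. The Kuhn–Tucker conditions for (A.5) therefore give

$$
z(p)=\sum_kM_ka_k+\nu\mathbf 1,\qquad a_k\in\partial\Pi_k(p),\quad M_k\ge0,\quad M_k\Pi_k(p)=0 .
$$

Homogeneity gives $a_k\cdot p=\Pi_k(p)$. Taking the inner product with $p$ shows that $\nu=0$.

If the expectation of a measurable family of convex functions is finite on an open set, each of its subgradients there is the expectation of an integrable selection of subgradients (Rockafellar and Wets, 1982). In (2), the expression inside each bracket is differentiable because the maximizing quantity is unique. Its gradient lists real revenue and the negatives of labor inputs. A subgradient of its positive part multiplies this vector by $1$ if the sale is profitable, by $0$ if it is unprofitable, and by a number in $[0,1]$ under indifference.

Thus $a_k$ is the expected net output of an optimal, possibly randomized, plan. The equation $z(p)=\sum_kM_ka_k$ says that all markets clear. ∎

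### A.5 Proof of Corollary 3.1

Fix an equilibrium with a connected trade network. By Theorem 3.1, any other equilibrium has the same prices after normalization. Almost all firms then make the same decisions in both.

Let $b_{in}$ be the expected value of $r-d$ earned in market $n$ by an entrant from $i$. By (3), both vectors of entrant masses, $M$ and $M'$, solve

$$
M_i\sum_nb_{in}=\sum_jM_jb_{ji}.
$$

The right side is positive, so all masses are positive. The ratios $\eta_i=M_i'/M_i$ satisfy $\sum_jM_jb_{ji}(\eta_j-\eta_i)=0$ for every $i$.

Let $I$ be the set on which $\eta_i$ is largest. The last equation shows that no sales enter $I$ from outside. Summing (3) over $I$ shows that none leave it. Connectedness therefore makes $\eta$ constant, and the revenue conditions force $\eta=1$.

In cases (a)–(c), Theorem 3.2 gives existence. Sufficiently productive firms sell everywhere, so the trade network is connected. In (a) and (b), indifference in a given market occurs at no more than one productivity level. In (c), a positive optimal quantity yields positive profit because the maximizer is unique. ∎

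## Appendix B Proof of Theorem 4.1

Fix $\sigma\in(1,3/2)$ and define

$$
\lambda^*=\frac{3-2\sigma}{4\sigma-2}\in(0,\tfrac12),\qquad \Lambda=[\lambda^*/2,\ 1/2].
$$

*Step 1: Technology.* Let $\epsilon>0$ be small, let $A$ be large, and write $\bar\varphi=1-\epsilon$. The economy is symmetric under the simultaneous exchange $1\leftrightarrow2$, $3\leftrightarrow4$. Set $f_m=0$. Choose unit labor requirements and destination-paid costs so that, when all $w_i$ and $B_n$ equal one, each firm faces the following opportunities.

| Link | Profit before fixed cost | Destination-paid cost |
|---|---|---|
| $1\to1$ | $1/\epsilon$ | $0$ |
| $1\to4$ | $1$ | $\bar\varphi$ |
| $3\to2$ | $1$ | $\bar\varphi$ |
| $3\to4$ | $1$ | $\bar\varphi$ |
| $3\to1$ | $A$ | $A$ |

Only these links and their mirror images are accessible. Entry costs are $F_1=F_2=1/\epsilon+\epsilon$ and $F_3=F_4=2\epsilon$.

Call $3\to1$ and $4\to2$ the *marginal* links. The other links are strictly profitable near unit prices. We distinguish six activities. Four consist of entering in a country and serving all its nonmarginal links, and two consist of serving a marginal link.

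Prices near one form an equilibrium if all six activities break even and positive activity levels clear the markets, provided each marginal level is below the corresponding entrant mass.

*Step 2: A symmetric equilibrium.* All six activities break even at unit prices. For $\lambda\in\Lambda$, set

$$
M_1=M_2=1,\qquad M_3=M_4=\lambda,\qquad a=\frac{(1-\lambda)(\sigma-\bar\varphi)}{\sigma-1}.
$$

Operate each marginal activity at level $a/A$. Since $a\le\sigma/(\sigma-1)$, we can choose $A$ independently of $\epsilon$ so that $a/A<\lambda$ throughout $\Lambda$. Define endowments by

$$
L_1=L_2=\sigma(1/\epsilon+\lambda+a),\qquad L_3=L_4=\sigma(1+\lambda).
$$

Revenue in market $n$ equals $L_n$. Labor demands in countries 1 and 3 are

$$
\sigma/\epsilon+(\sigma-\bar\varphi)+\bar\varphi\lambda+a=L_1,
$$

$$
2\lambda(\sigma-\bar\varphi)+(\sigma-1)a+\bar\varphi(1+\lambda)=L_3 .
$$

Hence unit prices are an equilibrium for each $\lambda\in\Lambda$.

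*Step 3: A curve of zero-profit prices.* Put $x_i=\ln w_i$, $\beta_n=\ln B_n$, $t_{in}=\sigma(\beta_n-x_i)$, and $y_{in}=(x_n-x_i)/2$. The six break-even conditions are

$$
e^{t_{11}}-1+\epsilon\big(e^{t_{14}}-\bar\varphi e^{2y_{14}}-\epsilon\big)=0,
$$

$$
e^{t_{32}}-\bar\varphi e^{2y_{32}}+e^{t_{34}}-\bar\varphi e^{2y_{34}}=2\epsilon,\qquad t_{31}=2y_{31},
$$

and their mirror images. They do not involve $\lambda$ and extend smoothly to $\epsilon=0$. At $\epsilon=0$, their linearizations at unit prices are

$$
t_{11}=0,\qquad t_{32}+t_{34}=2y_{32}+2y_{34},\qquad t_{31}=2y_{31},
$$

and the mirror equations. Given $(x_1,x_2)$, these imply $\beta_1=x_3=x_1$ and $\beta_2=x_4=x_2$, and then determine $\beta_3$ and $\beta_4$. The Jacobian in these six unknowns is therefore nonsingular.

The implicit function theorem gives zero-profit prices $p(\tau)$ with $x_1=0$ and $x_2=\tau$. They are jointly smooth in $(\tau,\epsilon)$ near $(0,0)$ and equal unit prices at $\tau=0$. Let dots denote derivatives in $\tau$. At $\tau=0$, up to errors $O(\epsilon)$,

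$$
(\dot y,\dot t)=\begin{cases}(0,0)&\text{on }1\to1\text{ and }3\to1,\\ (\tfrac12,\,2-\sigma)&\text{on }1\to4\text{ and }3\to4,\\ (\tfrac12,\,\sigma)&\text{on }3\to2.\end{cases} \tag{B.1}
$$

The mirror links have the opposite signs. With $\zeta_n=x_n-\beta_n$, we also have $\dot\zeta_4(0)=2(\sigma-1)/\sigma+O(\epsilon)$, which is positive for small $\epsilon$.

*Step 4: One market-clearing equation.* Fix a small $\epsilon>0$. The net output vector of an activity is the gradient of its profit in $(w,B)\in\mathbb R^8$. By Step 3, the six gradients are linearly independent at $p(\tau)$ for small $\tau$.

Since profits vanish along the curve, the gradients are orthogonal to both $p(\tau)$ and $\dot p(\tau)$. These two vectors are independent because $w_1=1$ and $w_2=e^\tau$. The gradients therefore span their orthogonal complement.

The vector $z(p)$ of Appendix A.4 is orthogonal to $p$. It is thus a linear combination of the six gradients exactly when $\dot p\cdot z(p)=0$, that is, when

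$$
\Phi(\tau,\lambda):=\sum_nL_n(\lambda)\,e^{x_n(\tau)}\,\dot\zeta_n(\tau)=0. \tag{B.2}
$$

The coefficients of the orthogonal projection of $z(p(\tau))$ on the gradients are continuous in $(\tau,\lambda)$. At $\tau=0$ they are the activity levels of Step 2. For small $\tau$, uniformly over $\Lambda$, they remain positive and the marginal levels remain below the entrant masses. Every solution of (B.2) with $\lambda\in\Lambda$ and sufficiently small $\tau$ is therefore an equilibrium.

*Step 5: A change of sign.* Apply identity (A.3) to the symmetric equilibrium and the prices $p(\tau)$. All activities break even at $p(\tau)$, so the integral involving $D$ vanishes. Thus

$$
\Psi(\tau,\lambda):=\sum_nL_ne^{x_n/2}\zeta_n=\int e^{x_i/2}XK_\sigma\,d\mu .
$$

Along the curve, $e^t-\varphi s^2\ge0$ on every link. With $s=e^y$, Taylor expansion of (4) gives

$$
K_\sigma=\big(\sigma-\tfrac12-\varphi\big)y^2+\tfrac12(t-y)^2+O\big((|y|+|t|)^3\big).
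$$

Hence $\Psi=Q_\epsilon(\lambda)\tau^2+O(\tau^3)$ for some coefficient $Q_\epsilon(\lambda)$.

We compute its limit as $\epsilon\to0$ using (B.1). The domestic links have weight $1/\epsilon$ and contribute $O(\epsilon)$. The marginal links have bounded weight and contribute $O(\epsilon^2)$. Links $1\to4$ and $3\to4$ have total weight $1+\lambda$ and limiting coefficient $(\sigma-1)(2\sigma-3)/4$. Link $3\to2$ has weight $\lambda$ and limiting coefficient $(\sigma-1)(2\sigma+1)/4$. Including the mirror links,

$$
Q_\epsilon(\lambda)\ \to\ \frac{\sigma-1}{2}\big[(1+\lambda)(2\sigma-3)+\lambda(2\sigma+1)\big]=(\sigma-1)(2\sigma-1)(\lambda-\lambda^*).
$$

Choose $\epsilon$ small enough that $Q_\epsilon(\lambda^*/2)<0<Q_\epsilon(1/2)$.

Since $x=\zeta=0$ at $\tau=0$, direct differentiation gives

$$
\Phi(0,\lambda)=\dot\Psi(0,\lambda)=0,\qquad
\dot\Phi(0,\lambda)=\sum_nL_n(\dot x_n\dot\zeta_n+\ddot\zeta_n)=\ddot\Psi(0,\lambda)=2Q_\epsilon(\lambda).
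$$

For sufficiently small $\tau>0$, therefore, $\Phi(\tau,\lambda^*/2)<0<\Phi(\tau,1/2)$. The intermediate value theorem gives $\lambda\in\Lambda$ with $\Phi(\tau,\lambda)=0$.

The economy with this $\lambda$ has three equilibria: unit prices, $p(\tau)$, and the mirror image of $p(\tau)$. Their wage ratios $w_2/w_1$ are $1$, $e^\tau$, and $e^{-\tau}$. Every accessible link is used, so the trade networks are connected. Finally, $\zeta_4(\tau)>0$, so country 4's real wage differs between the first two equilibria. ∎

## Appendix C Proofs for Section 5

### C.1 Proof of Theorem 5.1

Redefine $x_i=\ln(Y_i'/Y_i)$. Let $r_{im}$ be the total revenue of country $i$'s firms in market $m$ in the first equilibrium. Free entry and market clearing give $\sum_mr_{im}=Y_i$ and $\sum_ir_{im}=E_m$. Hence (3) holds with $d=0$.

The plans used in the first equilibrium earn nonpositive profit at the second equilibrium's prices. Together they use at most $\bar\ell_i$. Therefore $\sum_mr_{im}e^{\beta_m}\le Y_i'$, or

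$$
\sum_mr_{im}\big(e^{\beta_m-x_i}-1\big)\le0 .
$$

Treat each pair $(i,m)$ with $r_{im}>0$ as one sale, with $\sigma=1$ and $\varphi=0$. We have just verified (A.1) and (A.2). The rest of Appendix A.1 and all of Appendix A.3 now apply. ∎

### C.2 Proof of Theorem 5.2

A sale now has a home country $i$, a plant location $j$, and a destination $n$. Put $\sigma=\sigma_m$ and $X=r/\sigma$, keep $s$ as before, and define

$$
v=e^{(x_j-x_i)/2},\qquad t=\sigma(\beta_m-x_i)-(\sigma-1)(x_j-x_i).
$$

At the second equilibrium's prices, a firm can keep its plants and markets and reoptimize quantities. Profit before fixed costs becomes $Xe^{x_i}e^t$, and every fixed cost is multiplied by $e^{x_i}$. As in Appendix A.1, free entry gives

$$
\int e^{x_i/2}X(e^t-1)\,d\mu\le0 .
$$

Each sale absorbs expenditure $\sigma X$ in $n$ and pays $(\sigma-1)X$ to labor in $j$. By free entry, the remaining amounts $X$ accrue in total to labor in $i$. Equate each country's income and expenditure, weight country $l$ by $e^{x_l/2}$, and sum. This gives

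$$
\int e^{x_i/2}X\big[\sigma(s-1)-(\sigma-1)(v-1)\big]d\mu=0 .
$$

Since $\sigma\zeta_m=2\sigma\ln s-2(\sigma-1)\ln v-t$, inequality (5) holds with $K_\sigma$ replaced by

$$
\begin{aligned}
&s\sigma\zeta_m-2\big[\sigma(s-1)-(\sigma-1)(v-1)\big]+e^t-1\\
&\qquad=h(s)+2(\sigma-1)\,v\,h(s/v)+e^t\,h(se^{-t}).
\end{aligned}
$$

This is nonnegative and vanishes only at $s=v=1$, $t=0$. Appendix A.3 completes the proof. ∎

### C.3 Proof of Theorem 5.3

Let $Z_i$ be total use of country $i$'s bundle. Cost minimization gives $W_iL_i=\gamma_iw_iZ_i$. Final and intermediate expenditure therefore total $E_i=w_iZ_i$. Each equilibrium is thus an equilibrium of the model in Section 2 with endowments

$$
Z_i=\frac{L_i}{\gamma_i}\Big(\frac{w_i}{P_i}\Big)^{(1-\gamma_i)/\gamma_i}.
$$

By (1), $w_i/B_i=(w_i/P_i)^{1-1/\sigma_i}Z_i^{-1/\sigma_i}$. This is a constant times $(w_i/P_i)^{(\gamma_i\sigma_i-1)/(\gamma_i\sigma_i)}$. For two equilibria, it follows that

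$$
Z_i'=Z_ie^{\theta_i\zeta_i},\qquad \theta_i=\frac{(1-\gamma_i)\sigma_i}{\gamma_i\sigma_i-1}\ge0 .
$$

Lemma 3.1 uses only nonpositive profits at the comparison prices, so it applies in both directions even though $Z$ and $Z'$ may differ. Since $E_i'=E_ie^{x_i+\theta_i\zeta_i}$, the two left sides sum to

$$
\sum_iE_ie^{x_i/2}\,\zeta_i\big(1-e^{\theta_i\zeta_i}\big)\le0 .
$$

The two right sides are nonnegative, so both vanish. The conclusions follow as in Appendix A.3. Finally, $\zeta_i=0$ determines $w_i/P_i$ and hence $W_i/P_i=(w_i/P_i)^{1/\gamma_i}$. ∎
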